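# The KP-I equation is globally well-posed in $L^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that KP-I is globally well-posed in $L^2$ on the plane, on both cylinders and on every rectangular torus, for data of any size. The same holds in a scale of spaces joining $L^2$ to the energy space, and uniqueness in the energy space is unconditional. In particular, this settles the energy-space problem on the torus. We also prove that the subcritical line solitons and the lump are orbitally stable in $L^2$. The proof extends the method of commuting flows to this two-dimensional equation.

## 1. Introduction

We study real solutions of
$$u_t+u_{xxx}-3\partial_x^{-1}u_{yy}+6uu_x=0\quad\text{on }\ \mathbb D=(\mathbb R/\ell_1\mathbb Z)\times(\mathbb R/\ell_2\mathbb Z).\tag{1}$$
Here $\ell_1,\ell_2\in(0,\infty]$, and an infinite period means that the factor is $\mathbb R$. The function $6u(t,x,\sqrt3y)$ solves KP-I in the normalization of [R, RT].

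Write $\zeta=(\xi,\eta)$ and $\hat h(\zeta)=\int_{\mathbb D}e^{-i(x\xi+y\eta)}h$. Each frequency variable carries $(2\pi)^{-1}$ times Lebesgue measure, or $\ell^{-1}$ times counting measure on $2\pi\ell^{-1}\mathbb Z$. A symbol and its Fourier multiplier are denoted by the same letter. For $\xi\ne0$ put
$$p(\zeta)=(\xi^2+3\eta^2/\xi^2)^{1/2}.$$
Let $E^s$ be the space of real $u\in L^2$ with $\hat u=0$ a.e. on $\{\xi=0\}$ and $\|u\|_{E^s}=\|\langle p\rangle^s\hat u\|_2<\infty$. If $\ell_1=\infty$, then $E^0=L^2(\mathbb D;\mathbb R)$. If $\ell_1<\infty$, the definition imposes the usual condition of zero mean in $x$. The energy space is $E^1$, and the mass and energy are
$$M(u)=\int u^2,\qquad H(u)=\tfrac12\|pu\|_2^2-\int u^3 .$$

Equation (1) reads $u_t=X(u)$, with $X(u)=\partial_x(p^2u-3u^2)$. Let $P_\Lambda$ be the Fourier projection onto the bounded set $\{\xi\ne0,\ p\le\Lambda\}$. Then $P_\Lambda X:E^0\to E^0$ is Lipschitz on bounded sets. A *solution* is a weakly continuous curve in $E^0$ such that
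$$P_\Lambda u(t)-P_\Lambda u(t')=\int_{t'}^tP_\Lambda X(u(\tau))\,d\tau\quad\text{for all }\Lambda,t,t'.$$
A set $\mathcal U\subset E^s$ is *equicontinuous* if it is bounded and $\sup_{u\in\mathcal U}\|(1-P_\Lambda)u\|_{E^s}\to0$ as $\Lambda\to\infty$. Compact sets are equicontinuous.

### Previous results

Bourgain [B] proved in 1993 that KP-II is globally well-posed in $L^2$. For KP-I, Picard iteration fails [MST], and the flow on $\mathbb R^2$ is not uniformly continuous on bounded sets of the energy space [KT]. To my knowledge, the best results were the following.

- **Plane.** Ionescu, Kenig and Tataru [IKT] proved global well-posedness in $E^1$, and Guo and Molinet [GM] made it unconditional. Local well-posedness holds in $H^{s,0}=\langle\partial_x\rangle^{-s}L^2$ for $s>1/2$, by Guo [G] and by Kinoshita, Sanwal and Schippa [KSS]. The $L^2$ problem is stated as open in [G].
- **Cylinder $\mathbb R\times\mathbb T$.** Robert [R] proved global well-posedness in $E^1$, with uniqueness in an auxiliary space.
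- **Torus.** Ionescu and Kenig [IK] proved global well-posedness in $E^2$. Zhang [Z] proved local well-posedness in a Besov space strictly smaller than $E^1$. The preprint arXiv:1202.5801 had announced the energy-space result, but the published theorem is the Besov one, and [R] lists the energy-space problem as open.
- **Stability.** Orbital stability in $E^1$ is known for subcritical line solitons [RT, R] and for the lump [LW]. For KP-II, line solitons on the cylinder are stable in $L^2$ [MT].

### New results

**Theorem A.** *For every $\mathbb D$ there is a group $(S(t))_{t\in\mathbb R}$ of maps of $E^0$ with the following properties, for every $0\le s\le1$.*

1. *For $u_0\in E^0$, the curve $S(t)u_0$ solves (1). The map $(t,u_0)\mapsto S(t)u_0$ is continuous from $\mathbb R\times E^s$ to $E^s$.*
2. *Mass is conserved, and energy is conserved on $E^1$. If $\mathcal U$ is bounded, or equicontinuous, in $E^s$, then so is $\bigcup_{t\in\mathbb R}S(t)\mathcal U$. In particular, on a torus every orbit in $E^s$ is precompact.*
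3. *If $I\ni0$ is a compact interval and $u$ is a solution on $I$ that lies in $L^2(I;L^4)$, then $u(t)=S(t)u(0)$. This applies to every solution in $L^\infty(I;E^s)$ with $s>3/4$.*

Thus (1) is unconditionally globally well-posed in the energy space on every $\mathbb D$, and $S$ agrees with the finite-energy flows cited above. For $s\le3/4$, well-posedness has the same meaning as in [KV]: $S$ is the unique continuous extension of the flow on more regular data. We do not claim uniqueness among all $L^2$ solutions.

The line soliton and the lump of speed $c>0$ have profiles
$$Q_c=\frac c2\operatorname{sech}^2\frac{\sqrt c\,x}{2},\qquad W_c=4c\,\frac{3-cx^2+c^2y^2/3}{(3+cx^2+c^2y^2/3)^2}.$$

**Theorem B.** *Let $W=Q_c$ on $\mathbb R\times(\mathbb R/\ell_2\mathbb Z)$ with $c\ell_2<8\pi$, or let $W=W_c$ on $\mathbb R^2$. For every $\varepsilon>0$ there is $\varepsilon'>0$ such that*
$$\|u_0-W\|_2<\varepsilon'\quad\Longrightarrow\quad\sup_{t\in\mathbb R}\ \inf_{a\in\mathbb D}\|S(t)u_0-W(\cdot-a)\|_2\le\varepsilon .$$

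The condition $c\ell_2<8\pi$ is the condition $c<4/\sqrt3$ of [RT, R]. The conclusion fails for $c\ell_2>8\pi$ by [RT, Theorem 1.3].

### Method

We follow the commuting-flows scheme of Killip and Vişan [KV], and we use conserved quantities as in [KVZ]. It is remarked in [KSS] that these arguments had not been extended to higher-dimensional models such as KP.

The underlying algebra is classical: the Lax operator $i\partial_y+\partial_x^2+u$ [D], its Riccati expansion [ZS], and its Floquet solutions and their products [Kr]. Our Hamiltonians come from a Floquet eigenvalue at large imaginary quasimomentum.

The main new fact is that their vector fields are analytic on balls of $L^2$, uniformly in the periods. To prove it, we write the Floquet solution as $e^\phi(1+w)$, where $\phi$ has low and $w$ has high $x$-frequencies. Only derivatives of $\phi$ enter the equations, which removes the low-frequency divergence. A bilinear Schrödinger estimate, with $y$ as time, controls $w$. The proof of Theorem A uses no earlier well-posedness result.

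## 2. A bilinear estimate

For real $\kappa\ne0$ define
$$D_\pm=\partial_x^2\pm(i\partial_y+\kappa\partial_x),\qquad a_\pm=\frac\eta\xi\pm\xi,\qquad R_\pm=\frac1{\kappa+ia_\pm},$$
with $R_\pm=0$ on $\{\xi=0\}$. The symbol of $D_\pm$ vanishes only at $\zeta=0$, and equals $\pm i\xi(\kappa+ia_\pm)$ for $\xi\neq0$. Hence $R_\pm D_\pm=\pm\partial_x$. For the bilinear pairing $\int h_1h_2$, the transposes are $D_+^T=D_-$ and $R_+^T=R_-$. Let $\Pi$ be the projection onto $|\xi|\le|\kappa|$, and let $\Pi^\perp=1-\Pi$.

In this section $\kappa=1$ and $\ell_1,\ell_2\ge1$. Functions are complex-valued and all constants are absolute. In either frequency variable,
$$\int\langle(\theta-\theta_0)/L\rangle^{-\gamma}\,d\theta\lesssim_\gamma1+L\qquad(\gamma>1,\ L>0).\tag{2}$$

Let $b_\pm=1$ for $|\xi|\le1$ and $b_\pm=\langle a_\pm\rangle^{1/4}$ for $|\xi|>1$. Define
$$\|F\|_{Y_\pm}=\|b_\pm^{-1}\hat F\|_2,\qquad\|h\|_{Z_\pm}=\|b_\pm\hat h\|_2 .$$
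Then $Z_\pm\subset L^2\subset Y_\pm$, and $Y_\pm$ is dual to $Z_\mp$ for the bilinear pairing. With $F\in Y_\pm$ we associate
$$f=\Pi F,\qquad v=\pm R_\pm f,\qquad w=D_\pm^{-1}\Pi^\perp F.\tag{3}$$

**Lemma 1.** *We have*
$$\|v\|_2+\|v\|_\infty\lesssim\|f\|_2,\qquad\|w\|_{Z_\pm}+\|w_x\|_{Z_\pm}\lesssim\|\Pi^\perp F\|_{Y_\pm},\tag{4}$$
$$\|wh\|_2\lesssim\|\Pi^\perp F\|_{Y_\pm}\|h\|_{Z_\mp},\qquad\|wh\|_{Y_\pm}\lesssim\|\Pi^\perp F\|_{Y_\pm}\|h\|_2.\tag{5}$$

*Proof.* By reflection in $y$, it suffices to treat the upper sign. The symbol of $R_+\Pi$ is bounded, and it is square integrable by (2). This gives the bounds on $v$. Next,
$$|\hat w|=|\xi|^{-1}\langle a_+\rangle^{-3/4}c(\zeta),\qquad\|c\|_2=\|\Pi^\perp F\|_{Y_+},$$
with $c$ supported in $|\xi|>1$. This gives the rest of (4).

The second estimate in (5) follows from the first by duality. For the first, we bound $|\hat w|*|\hat h|$. Let $\zeta_1,\zeta_2$ be the frequencies of $w,h$, and let $\zeta=\zeta_1+\zeta_2$.

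*The region $|\xi_2|\le2|\xi_1|$.* Decompose into the pieces $2^k<|\xi|\le2^{k+1}$, $k\ge0$, including $|\xi|\le1$ in the piece $k=0$. By Cauchy–Schwarz and (2),
$$\|\hat w_k\|_{L^2_\xi L^1_\eta}\lesssim2^{-k/2}\|c_k\|_2,\qquad\|\hat h_l\|_{L^1_\xi L^2_\eta}\lesssim2^{l/2}\|h_l\|_2 .$$
By Young's inequality, this region contributes at most
$$C\sum_{l\le k+1}2^{(l-k)/2}\|c_k\|_2\|h_l\|_2\lesssim\|c\|_2\|h\|_2 .$$

*The region $|\xi_2|>2|\xi_1|$.* Here $|\xi_1|,|\xi_2|\le2|\xi|$ and $|\xi_2|>1$. The identity
$$\xi_1a_+(\zeta_1)+\xi_2a_-(\zeta_2)=\xi\,(2\xi_1+a_-(\zeta))$$
gives $\langle2\xi_1+a_-(\zeta)\rangle\lesssim\langle a_+(\zeta_1)\rangle\langle a_-(\zeta_2)\rangle$. For fixed $\zeta$, integration over the region therefore gives
$$\begin{aligned}\int\frac{d\zeta_1}{\xi_1^2\langle a_+(\zeta_1)\rangle^{3/2}\langle a_-(\zeta_2)\rangle^{1/2}}&\lesssim\int_{|\xi_1|>1}\frac{d\zeta_1}{\xi_1^2\langle a_+(\zeta_1)\rangle^{5/4}\langle2\xi_1+a_-(\zeta)\rangle^{1/4}}\\&\lesssim\int_{|\xi_1|>1}\frac{d\xi_1}{|\xi_1|\langle2\xi_1+a_-(\zeta)\rangle^{1/4}}\lesssim1 .\end{aligned}$$
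We used (2), and then Hölder's inequality with exponents $5/4$ and $5$. Cauchy–Schwarz in $\zeta_1$ now bounds the contribution by $C\|c\|_2\|h\|_{Z_-}$. ∎

## 3. The generating function

Let $\kappa_0=\max(1,\ell_1^{-1},\ell_2^{-1/2})$.

**Proposition 2.** *There is an absolute $\delta>0$ with the following property. For $\kappa\ge\kappa_0$ there are holomorphic maps $\alpha_\kappa:B_\kappa\to\mathbb C$ and $g_\kappa:B_\kappa\to L^2$ on the ball*
$$B_\kappa=\{u\in L^2(\mathbb D;\mathbb C):\|u\|_2<\delta\kappa^{1/2}\}$$
*which vanish at $0$ and satisfy (i)–(iii).*

*(i) The maps $g_\kappa$ and $\partial_xg_\kappa$ are bounded and holomorphic into $L^2$, and they commute with translations. The function $\alpha_\kappa$ is translation invariant, and*
$$d\alpha_\kappa(u)h=\int g_\kappa(u)h.\tag{6}$$

*(ii) For real $u$ put $G_\kappa(u)=\operatorname{Re}g_\kappa(u)$. For $\kappa,\lambda\ge\kappa_0$ and real $u\in B_\kappa\cap B_\lambda$,*
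$$\int G_\kappa(u)\,\partial_xG_\lambda(u)=0.\tag{7}$$

*(iii) The homogeneous Taylor terms $g_\kappa^{(k)}$ satisfy*
$$g_\kappa^{(1)}=2R_-R_+u,\qquad g_\kappa^{(2)}=2R_-R_+\big[(R_+u)^2\big]+4R_-\big[(R_+u)(R_-R_+u)\big],\tag{8}$$
$$\big\|\widehat{g_\kappa^{(k)}}\big\|_\infty\lesssim\kappa^{-3}\Big(\frac{\|u\|_2}{\delta\kappa^{1/2}}\Big)^k\qquad(k\ge2).\tag{9}$$
*If $\hat u$ is supported in a compact set, then $\widehat{g^{(k)}_\kappa}$ is supported in its $k$-fold sumset.*

*Proof.* **Step 1: construction for $\kappa=1$ and $\ell_1,\ell_2\ge1$.** For each sign, with the notation (3), consider the equation
$$F=-u-N,\qquad N=v^2+2vw_x+(u+f+v^2)w.\tag{10}$$
By Lemma 1, $N$ is a continuous polynomial map from $L^2\times Y_\pm$ to $Y_\pm\cap L^1$, with terms of degrees two and three. For small $\delta$, the contraction principle gives a solution $F_\pm$, holomorphic in $u\in B_1$, with $\|F_\pm\|_{Y_\pm}\le2\|u\|_2$. Define
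$$\begin{aligned}\alpha&=\int N_+,\qquad n=(1+w_+)(1+w_-),\\J&=(v_+-v_-)n+(1+w_-)\partial_xw_+-(1+w_+)\partial_xw_-,\\\Theta_1&=v_++v_-,\qquad i\Theta_2=f_+-f_--\partial_x(v_+-v_-)-\Theta_1 .\end{aligned}$$
By Lemma 1, the functions $n-1$, $n_x$, $J$ and $\Theta=(\Theta_1,\Theta_2)$ are holomorphic into $L^2$, with norms $O(\|u\|_2)$. The same holds for $\Theta_1$ in $L^\infty$. It also holds for $\hat\Theta$ in $L^1_\xi L^2_\eta$, since $\Theta=\Pi\Theta$.

Let $\mathcal B$ have symbol $-\xi/(\xi+i\eta)$, with value $0$ at the origin. We solve the linear equation
$$r-1=(1-\Delta)^{-1}\big[\mathcal B(rJ)-r(n-1)-\operatorname{div}(r\Theta)\big]\tag{11}$$
for $r-1$ in the space $\mathcal W=\{z:\hat z\in L^1\cap L^2\}$.

Multiplication by $r$ has norm at most $1+\|r-1\|_{\mathcal W}$, both on $L^2$ and on functions with Fourier transform in $L^1_\xi L^2_\eta$. The symbol $(1+|\zeta|^2)^{-1}$ lies in $L^2\cap L^\infty$, and $|\zeta|(1+|\zeta|^2)^{-1}\le\langle\eta\rangle^{-1}$. So the right side of (11) is an affine map of $\mathcal W$ whose constant and linear parts are $O(\|u\|_2)$. For small $\delta$, a Neumann series gives a bounded holomorphic solution.

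Set $g=rn-1$. This is bounded and holomorphic into $L^2$. The construction commutes with translations. We will prove that
$$g=\mathcal B(rJ),\qquad\partial_xg=r(\Theta_1n+n_x).\tag{12}$$
The second identity shows that $\partial_xg$ is bounded and holomorphic into $L^2$.

**Step 2: scaling.** For $\kappa\ge\kappa_0$, put $\tilde u(x,y)=\kappa^{-2}u(x/\kappa,y/\kappa^2)$. Its periods are at least one, and $\|\tilde u\|_2=\kappa^{-1/2}\|u\|_2$. Define
$$\alpha_\kappa(u)=\kappa^{-1}\alpha(\tilde u),\qquad g_\kappa(u)(x,y)=g(\tilde u)(\kappa x,\kappa^2y).$$

Equations (10) and (11) determine all Taylor terms recursively, by finitely many products and Fourier multipliers. This proves the support statement.

The Taylor series converge throughout the balls, and their terms are continuous polynomials. It therefore suffices to prove (6), (7), (8) and (12) as identities of formal power series in $\epsilon$, with $u=\epsilon q$. By density and polarization, we may take $q$ and all test functions to be real, with Fourier transforms that are restrictions of functions in $C_c(\mathbb R^2)$.

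**Step 3: the identities on a torus.** Now every coefficient of every series is a trigonometric polynomial. All computations in this step take place in formal power series.

First take $\kappa=1$. Let $-\mu_\pm$ be the mean of $f_\pm$, and solve $D_\pm\phi_\pm=f_\pm+\mu_\pm$ with $\phi_\pm$ of mean zero. Then $\partial_x\phi_\pm=v_\pm$. Put $m_\pm=e^{\phi_\pm}(1+w_\pm)$. Omitting the signs, we have
$$e^{-\phi}(D+u-\mu)m=Dw+2vw_x+(f+v^2+u)(1+w)=F+u+N=0 .$$
Pairing the equation for $m_+$ with $m_-$ gives $\mu_+=\mu_-=:\mu$. Thus
$$(D_\pm+u)m_\pm=\mu m_\pm,\qquad|\mathbb D|\,\mu=\int u+\alpha .\tag{13}$$
Add a scalar series to $\phi_+$ so that $\rho=m_+m_-$ has mean one.

Let $r'=e^{\phi_++\phi_-}$. The definitions give
$$\nabla r'=r'\Theta,\qquad\rho=r'n,\qquad m_-\partial_xm_+-m_+\partial_xm_-=r'J.$$
By (13),
$$0=m_-D_+m_+-m_+D_-m_-=\partial_x(r'J)+(i\partial_y+\partial_x)\rho .$$
Hence $\rho-1=\mathcal B(r'J)$. Together with $\Delta r'=\operatorname{div}(r'\Theta)$, this shows that $r'$ solves (11). That equation has only one formal solution, since $J$, $n-1$ and $\Theta$ are $O(\epsilon)$. So $r'=r$ and $g=\rho-1$, and (12) follows. By scaling, we obtain series satisfying (13) and $g_\kappa=m_+m_--1$ for every $\kappa\ge\kappa_0$.

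*Proof of (6).* Replace $q$ by $q+\tau h$, differentiate the equation for $m_+$ at $\tau=0$, and pair with $m_-$. This gives $|\mathbb D|\,\partial_\tau\mu=\epsilon\int h\rho$. By (13), this is (6).

*Proof of (8).* The series $\psi=\partial_x\log m_+$ satisfies $D_+\log m_++\psi^2+u=\mu$. Therefore $\psi=-R_+(u+\psi^2)$ and $\alpha_\kappa=\int\psi^2$. It follows that
$$\alpha_\kappa=\int(R_+u)^2+2\int(R_-R_+u)(R_+u)^2+O(\epsilon^4).$$
Taking gradients gives (8).

*Proof of (7).* Let $m_\pm,\mu$ and $m'_\pm,\mu'$ solve the eigenvalue equations in (13), for the same $u$ and for real parameters $\kappa\ne\kappa'$. Set $\rho'=m'_+m'_-$, $\nu=(\kappa-\kappa')/2$, $\sigma=(\kappa+\kappa')/2$, and
$$\begin{aligned}K&=m_+m'_-,&\Omega&=m'_-\partial_xm_+-m_+\partial_xm'_-,\\K'&=m'_+m_-,&\Omega'&=m_-\partial_xm'_+-m'_+\partial_xm_- .\end{aligned}$$
The eigenvalue equations give
$$\begin{aligned}(\partial_x+\nu)\Omega+(i\partial_y+\sigma\partial_x-\mu+\mu')K&=0,\\(\partial_x-\nu)\Omega'+(i\partial_y+\sigma\partial_x+\mu-\mu')K'&=0 .\end{aligned}$$
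Since $\nu$ is real and nonzero, $\partial_x\pm\nu$ is invertible. Thus $\Omega=\Gamma K$ and $\Omega'=\Gamma^TK'$, where
$$\Gamma=-(\partial_x+\nu)^{-1}(i\partial_y+\sigma\partial_x-\mu+\mu').$$
Expanding the products shows that $K\Omega'-K'\Omega=\rho\rho'_x-\rho'\rho_x$. Hence
$$2\int\rho\rho'_x=\int(K\,\Gamma^TK'-K'\,\Gamma K)=0 .$$
For real $u$, the pair $(\overline{m_-},\overline{m_+})$ solves the eigenvalue equations with parameter $-\kappa$ and eigenvalue $\bar\mu$. If $\kappa\ne\lambda$, we apply the last identity to the four pairs of parameters $(\pm\kappa,\pm\lambda)$ and add. This gives (7). The case $\kappa=\lambda$ is trivial.

**Step 4: the other domains.** Pair (8) and (12) with a test function, and take one homogeneous part of any of the four identities. It asserts the vanishing of a finite sum of integrals over a hyperplane $\zeta_1+\dots+\zeta_k=0$.

Each integrand is a product of $C_c$ functions of the individual $\zeta_j$ and of symbols evaluated at sums over nonempty proper subsets of the $\zeta_j$. The symbols do not depend on $\mathbb D$, and they are locally bounded. They are continuous off finitely many lines $\xi=\text{const}$, and continuous in $\eta$ for each fixed $\xi$. So the integrands are Riemann integrable in the non-discrete variables.

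Replace each infinite period by $L$. By Step 3, the identity holds for the resulting Riemann sums. Letting $L\to\infty$ proves it on $\mathbb D$.

**Step 5: proof of (9).** Take $\kappa=1$. We have $v_\pm+\partial_xw_\pm=\pm R_\pm F_\pm$. So (10) and (12) give
$$\begin{aligned}g+\mathcal B(R_++R_-)u=\mathcal B\big[&-R_+N_+-R_-N_-+(v_+-v_-)(n-1)\\&+w_-\partial_xw_+-w_+\partial_xw_-+(r-1)J\big].\end{aligned}$$
The functions $N_\pm$ and the four products are bounded and holomorphic into $L^1$, and the multipliers are bounded. Hence the Fourier transform of the right side is bounded and holomorphic into $L^\infty$. Cauchy's estimates and scaling give (9). ∎

## 4. Regularized Hamiltonians

From now on $u$ is real, and constants may depend on $\mathbb D$. For $u\in E^0\cap B_\kappa$ define
$$H_\kappa(u)=\tfrac12\kappa^2M(u)-\tfrac12\kappa^4\operatorname{Re}\alpha_\kappa(u).$$
By (6) and (8), its quadratic part is $\frac12\|p_\kappa u\|_2^2$, where
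$$p_\kappa^2=\kappa^2-\kappa^4\operatorname{Re}(R_+R_-)=\frac1{a_+-a_-}\int_{a_-}^{a_+}\frac{\kappa^2a^2(3\kappa^2+a^2)}{(\kappa^2+a^2)^2}\,da .$$
The second equality follows by partial fractions; a primitive of the integrand is $\kappa^2a^3/(\kappa^2+a^2)$.

The average of $3a^2$ over the same interval is $p^2$, and $\max|a_\pm|\sim p$. The integrand is comparable to $\min(a^2,\kappa^2)$, and it lies between $3a^2-5a^4/\kappa^2$ and $3a^2$. Therefore
$$p_\kappa\sim\min(p,\kappa),\qquad p_\kappa^2\le2\kappa^2,\qquad0\le p^2-p_\kappa^2\lesssim\kappa^{-2}p^4.\tag{14}$$
Put
$$[u]_\kappa^2=\|u\|_2^2+\|p_\kappa u\|_2^2,\qquad I_\kappa=p_\kappa/p .$$
The multiplier $I_\kappa$ is an analogue of the smoothing operator of the I-method [CKSTT]. For $\xi\ne0$,
$$|1-\kappa R_\pm|+|1-I_\kappa|\lesssim p_\kappa/\kappa.\tag{15}$$

For $\Lambda\ge1$, the set $\{p\le\Lambda\}$ lies in $\{|\xi|\le\Lambda,\ |\eta|\le\Lambda^2\}$, so it has measure $O(\Lambda^3)$. Bernstein's inequality and a dyadic decomposition in $p$ give
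$$\|h\|_3^2\lesssim\|h\|_2\|h\|_{E^1},\qquad E^s\subset L^4\quad(s>3/4).\tag{16}$$
These also hold in the complexified spaces.

**Lemma 3.** *For $u\in E^0\cap B_\kappa$,*
$$|H_\kappa(u)-H(I_\kappa u)|\lesssim\kappa^{-1/2}\|u\|_2[u]_\kappa^2 .$$

*Proof.* Let $U=\kappa R_+\Pi u$. By Cauchy–Schwarz,
$$\|U\|_\infty^2\lesssim[u]_\kappa^2\Big(\int_{p\le\kappa}\langle p\rangle^{-2}d\zeta+\int_{|\xi|\le\kappa}|R_+|^2d\zeta\Big)\lesssim\kappa[u]_\kappa^2 .$$

Pass to the rescaled function $\tilde u$, and use (10) with the upper sign. Put
$$\varepsilon=\|\tilde u\|_2,\qquad\beta=\kappa^{-3/2}[u]_\kappa,\qquad v_0=-R_+\Pi\tilde u,\qquad w_0=-D_+^{-1}\Pi^\perp\tilde u .$$
The bound on $U$ and (14) give $\|v_0\|_\infty+\|\Pi^\perp\tilde u\|_2\lesssim\beta$. The remainders are
$$v_1=v-v_0=-R_+\Pi N,\qquad w_1=w-w_0=-D_+^{-1}\Pi^\perp N.$$
By Lemma 1, with absolute constants,
$$\|N\|_{Y_+}\lesssim\varepsilon\big(\|v\|_\infty+\|\Pi^\perp F\|_{Y_+}\big)\lesssim\varepsilon\big(\|v_0\|_\infty+\|\Pi^\perp\tilde u\|_2+\|N\|_{Y_+}\big).$$
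We fix $\delta$ small enough to absorb the last term. Then $\|N\|_{Y_+}\lesssim\varepsilon\beta$, and so $\|v_1\|_2+\|w_1\|_2\lesssim\varepsilon\beta$. Since $\tilde u+f=\Pi^\perp\tilde u-\Pi N$, we also get
$$\|v\|_\infty+\|\Pi^\perp F\|_{Y_+}+\|\tilde u+f+v^2\|_2\lesssim\beta .$$
Another application of Lemma 1 gives $\|N-v_0^2\|_{Y_+}\lesssim\beta^2$.

The integrals $\int vw_x$ and $\int fw$ vanish because the Fourier supports are disjoint. So
$$\alpha=\int v^2+\int\tilde uw+\int v^2w .$$
Its quadratic part is $\alpha^{(2)}=\int v_0^2+\int\tilde uw_0$. The terms $\int v_1^2$, $\int(\Pi^\perp\tilde u)w_1$ and $\int v^2w$ are $O(\varepsilon\beta^2)$. Hence
$$\alpha-\alpha^{(2)}=2\int v_0v_1+O(\varepsilon\beta^2)=-2\int(R_-v_0)v_0^2+O(\varepsilon\beta^2).$$
Undoing the scaling, we obtain
$$H_\kappa(u)=\tfrac12\|p_\kappa u\|_2^2-\operatorname{Re}\int(\kappa R_-U)U^2+O\big(\kappa^{-1/2}\|u\|_2[u]_\kappa^2\big).$$

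For $|\xi|\le\kappa$ we have $p\lesssim\kappa+|a_+|$, so $p|\kappa R_+|\lesssim p_\kappa$. With (15), this shows that each $h\in\{U,\ \kappa R_-U,\ I_\kappa u\}$ satisfies
$$\|h\|_2\le\|u\|_2,\qquad\|h\|_{E^1}\lesssim[u]_\kappa,\qquad\|h-u\|_2\lesssim\kappa^{-1}[u]_\kappa.\tag{17}$$
By (16), $\|h\|_3^2\lesssim\|u\|_2[u]_\kappa$, and any two of these functions differ by $O(\kappa^{-1/2}[u]_\kappa)$ in $L^3$. So we may replace the cubic term by $\int(I_\kappa u)^3$. ∎

Fix $A>0$, and let $\mathcal K_A=\{u\in E^0:\|u\|_2\le A\}$. By Lemma 3, (16) and Young's inequality, there is $\kappa_A\ge\kappa_0$ with $\delta\kappa_A^{1/2}\ge2A$ such that
$$\tfrac14[u]_\kappa^2-C_A\le H_\kappa(u)\le[u]_\kappa^2+C_A\qquad(u\in\mathcal K_A,\ \kappa\ge\kappa_A).\tag{18}$$
For $\mathcal U\subset\mathcal K_A$, let $\mathcal U^*$ be the set of $u\in\mathcal K_A$ for which some $u_0\in\mathcal U$ satisfies
$$M(u)=M(u_0)\quad\text{and}\quad H_\kappa(u)=H_\kappa(u_0)\ \text{ for all }\kappa\ge\kappa_A.$$

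**Lemma 4.** *Let $0\le s\le1$. If $\mathcal U$ is bounded, or equicontinuous, in $E^s$, then so is $\mathcal U^*$. If $u,u_0$ are as above and $u_0\in E^1$, then $H(u)=H(u_0)$.*

*Proof.* By (18),
$$[u]_\kappa^2\le4[u_0]_\kappa^2+8C_A.\tag{19}$$
Let $\Lambda\ge\kappa_A$. If $s=0$, take $\kappa=\Lambda$ and divide by $\Lambda^2$. If $0<s<1$, integrate (19) against $\kappa^{2s-3}d\kappa$ over $[\Lambda,\infty)$. In both cases (14) gives
$$\int\omega_\Lambda|\hat u|^2\lesssim_s\int\omega_\Lambda|\hat u_0|^2+C_A\Lambda^{2s-2},\qquad\omega_\Lambda=\langle p\rangle^2(\Lambda+p)^{2s-2}.$$
The weight $\omega_\Lambda$ is $O(\langle p\rangle^{2s})$, and it is comparable to $\langle p\rangle^{2s}$ for $p\ge\Lambda$. As $\Lambda\to\infty$, it tends to zero uniformly for bounded $p$. This proves both claims for $s<1$.

For $s=1$, letting $\kappa\to\infty$ in (19) gives boundedness, by Fatou's lemma. On bounded subsets of $E^1$, Lemma 3, (16) and (17) give
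$$H(u)-H_\kappa(u)=\tfrac12\int(p^2-p_\kappa^2)|\hat u|^2+O(\kappa^{-1/2}).\tag{20}$$
So $H_\kappa\to H$ pointwise on $E^1$, and $H(u)=H(u_0)$. Then (20) gives
$$\int(p^2-p_\kappa^2)|\hat u|^2=\int(p^2-p_\kappa^2)|\hat u_0|^2+O(\kappa^{-1/2}).$$
If $\mathcal U$ is equicontinuous, the right side tends to zero uniformly, by (14). The weight $p^2-p_\kappa^2$ is nonnegative, and it is at least $p^2/2$ for $p\ge2\kappa$. So $\mathcal U^*$ is equicontinuous. ∎

The Hamiltonian vector field of $H_\kappa$ is
$$X_\kappa(u)=\kappa^2u_x+V_\kappa(u),\qquad V_\kappa(u)=-\tfrac12\kappa^4\partial_xG_\kappa(u).$$

**Lemma 5.** *Fix $\Lambda\ge1$ and let $\kappa\to\infty$.*

*(a) $P_\Lambda X_\kappa(u)\to P_\Lambda X(u)$ in $L^2$, uniformly on equicontinuous subsets of $E^0$.*

*(b) If $u=P_\Lambda u\in E^0$, then $X_\kappa(u)\to X(u)$ in $L^2$.*

*Proof.* Let $u\in\mathcal K_A$. The symbol $R_+R_-$ is even, so (8) gives
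$$X_\kappa(u)-X(u)=\partial_x(p_\kappa^2-p^2)u-\partial_x\operatorname{Re}\big(\tfrac12\kappa^4g_\kappa^{(2)}-3u^2\big)-\tfrac12\kappa^4\sum_{k\ge3}\partial_x\operatorname{Re}g_\kappa^{(k)}.$$
On $\{p\le\Lambda\}$, the first term is $O(\kappa^{-2})$ in $L^2$ by (14), and the last is $O(\kappa^{-1/2})$ by (9).

By (15), the products $(\kappa R_+u)^2$ and $(\kappa R_+u)(\kappa^2R_-R_+u)$ differ from $u^2$ by $O(A\kappa^{-1}[u]_\kappa)$ in $L^1$. By (8) and (15), the Fourier transform of the middle term is therefore bounded by
$$C\kappa^{-1}\big(A|\xi|\,[u]_\kappa+A^2|\xi|p\big).$$
Here $|\xi|p\lesssim\xi^2+|\eta|$, and $\kappa^{-1}[u]_\kappa\to0$ uniformly on equicontinuous sets. This proves (a).

In case (b), the first term has Fourier support in $\{p\le\Lambda\}$, and the second in a fixed bounded set. The same bounds show that both tend to zero. The transform of $g_\kappa^{(k)}$ is supported in $\{|\xi|\le k\Lambda,\ |\eta|\le k\Lambda^2\}$. By (9), the last term has norm at most
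$$C_\Lambda\,\kappa\sum_{k\ge3}k^2\big(A\delta^{-1}\kappa^{-1/2}\big)^k=O(\kappa^{-1/2}).\qquad∎$$

## 5. Existence and continuity

Let $\kappa,\lambda\ge\kappa_A$. We work on the open ball of radius $2A$ in $L^2(\mathbb D;\mathbb R)$.

**The regularized flows.** By Proposition 2, $V_\kappa$ is a smooth vector field with values in $E^0$. By Cauchy's estimates, it is Lipschitz on every smaller concentric ball.

Translation invariance and (6) give $\int G_\kappa(u)u_x=0$ when $u_x\in L^2$. By density, $\int uV_\kappa(u)=0$ throughout the ball. So $V_\kappa$ generates a global smooth flow $\Psi_\kappa(t)$ that conserves mass and preserves $E^0$. By (6) and (7), it conserves $\operatorname{Re}\alpha_\lambda$.

The operator $dG_\kappa(u)$ is a Hessian, so it is symmetric. Differentiating (7) therefore gives
$$dG_\kappa(u)[\partial_xG_\lambda(u)]=dG_\lambda(u)[\partial_xG_\kappa(u)].$$
Applying $\partial_x$ shows that the Lie bracket $[V_\kappa,V_\lambda]$ vanishes. So the flows $\Psi_\kappa$ commute with each other. They also commute with translations. Set
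$$\Phi_\kappa(t)=e^{t\kappa^2\partial_x}\Psi_\kappa(t).$$
These flows commute, conserve $M$ and every $H_\lambda$, and satisfy
$$\tfrac d{dt}P_\Lambda\Phi_\kappa(t)u_0=P_\Lambda X_\kappa(\Phi_\kappa(t)u_0).\tag{21}$$

**Convergence.** Let $\mathcal U\subset\mathcal K_A$ be equicontinuous in $E^0$, and let $u_0\in\mathcal U$. The path $z(\tau)=\Phi_\kappa(\tau)\Phi_\lambda(t-\tau)u_0$ lies in $\mathcal U^*$. By commutativity,
$$\tfrac d{d\tau}P_\Lambda z=P_\Lambda(X_\kappa-X_\lambda)(z).$$
Hence
$$\|\Phi_\kappa(t)u_0-\Phi_\lambda(t)u_0\|_2\le2\sup_{u\in\mathcal U^*}\|(1-P_\Lambda)u\|_2+|t|\sup_{u\in\mathcal U^*}\|P_\Lambda(X_\kappa-X_\lambda)(u)\|_2 .$$
By Lemma 4, the first term is small for large $\Lambda$. For fixed $\Lambda$, the second tends to zero as $\kappa,\lambda\to\infty$, by Lemma 5(a). Thus the limit
$$S(t)u_0=\lim_{\kappa\to\infty}\Phi_\kappa(t)u_0\tag{22}$$
exists in $L^2$, uniformly for bounded $t$ and for $u_0$ in an equicontinuous set.

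**Proof of Theorem A, parts 1 and 2.** Convergent sequences are equicontinuous, so (22) shows that $S$ is jointly continuous on $\mathbb R\times E^0$. The group law passes to the limit, by continuity of $S$ and uniform convergence on $\{u_0\}^*$. Integrating (21) and applying Lemma 5(a) shows that $S(t)u_0$ solves (1).

The functions $M$ and $H_\lambda$ are continuous in $L^2$, so $S$ conserves them. Hence $S(t)\mathcal U\subset\mathcal U^*$ for every $\mathcal U\subset\mathcal K_A$ and every $t$. Lemma 4 now gives part 2. Precompactness on a torus follows because $P_\Lambda$ then has finite rank.

Finally, a sequence that converges in $L^2$ and is equicontinuous in $E^s$ converges in $E^s$. This gives joint continuity on $\mathbb R\times E^s$. ∎

## 6. Uniqueness

We need two facts about the regularized flows. Let $u\in\mathcal K_A$ and $\kappa\ge\kappa_A$.

**First fact.** If $u=P_{\Lambda'}u$ for some $\Lambda'$, then
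$$\int G_\kappa(u)X(u)=0,\qquad P_\Lambda\,d\Phi_\kappa(t)(u)[X(u)]=P_\Lambda X(\Phi_\kappa(t)u).\tag{23}$$
To see this, first replace $X$ by $X_\lambda$. The first identity then follows from (7) and translation invariance. The second follows by differentiating
$$P_\Lambda\Phi_\kappa(t)\Phi_\lambda(\tau)u=P_\Lambda\Phi_\lambda(\tau)\Phi_\kappa(t)u$$
at $\tau=0$. Now let $\lambda\to\infty$ and use both parts of Lemma 5.

**Second fact.** For real $h$ with $h,h_x\in L^2$,
$$\|P_\Lambda\,d\Phi_\kappa(t)(u)[h_x]\|_2\le\Lambda e^{C_{\kappa,A}|t|}\|h\|_2.\tag{24}$$
Indeed, $\partial_xdG_\kappa$ is bounded on $L^2$, uniformly on $\mathcal K_A$. By symmetry of $dG_\kappa$ and duality,
$$\|dG_\kappa[k_x]\|_2\le C_{\kappa,A}\|k\|_2\qquad\text{whenever }k,k_x\in L^2.$$
Let $\theta(t)=d\Psi_\kappa(t)(u)[h_x]$. The linearized equation says that $\theta=k_x$, where
$$k(t)=h-\tfrac12\kappa^4\int_0^tdG_\kappa(\Psi_\kappa(\tau)u)[\theta(\tau)]\,d\tau .$$
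Gronwall's inequality gives $\|k(t)\|_2\le e^{C_{\kappa,A}|t|}\|h\|_2$, and (24) follows.

**Proof of Theorem A, part 3.** Let $u\in L^2(I;L^4)$ be a solution, with $u_0=u(0)$. By weak continuity, it takes values in some $\mathcal K_A$.

Choose an even $\chi\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ near $0$. Let $T_j$ have symbol $\chi(\xi/j)\chi(\eta/j)(1-\chi(j\xi))$. These operators are uniformly bounded on $L^2$ and on $L^4$. On both spaces they converge strongly to an operator $T_\infty$. It is the identity if $\ell_1=\infty$, and it removes the $x$-mean otherwise.

The curve $u_j=T_ju$ is Lipschitz in $L^2$ and lies in the range of some $P_{\Lambda_j}$. It satisfies
$$\partial_tu_j=X(u_j)+\partial_xe_j,\qquad e_j=3\big(T_\infty(u_j^2)-T_j(u^2)\big).$$
Since $u\in L^2(I;L^4)$, dominated convergence gives $e_j\to0$ in $L^1(I;L^2)$.

By (23),
$$\tfrac d{dt}\operatorname{Re}\alpha_\kappa(u_j)=-\int e_j\,\partial_xG_\kappa(u_j).$$
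The functions $\partial_xG_\kappa(u_j)$ are bounded in $L^2$. Letting $j\to\infty$ shows that $\operatorname{Re}\alpha_\kappa(u(t))$ is constant, for every $\kappa\ge\kappa_A$.

By (18), $\kappa^{-2}H_\kappa\to0$ pointwise on $E^0$. Equivalently, $\kappa^2\operatorname{Re}\alpha_\kappa\to M$. So $u$ conserves mass too, and $u(t)\in\{u_0\}^*$ for all $t\in I$.

Now put $z_j(t)=\Phi_\kappa(-t)u_j(t)$. By (21) and (23),
$$\tfrac d{dt}P_\Lambda z_j=P_\Lambda(X-X_\kappa)(z_j)+P_\Lambda\,d\Phi_\kappa(-t)(u_j)[\partial_xe_j].$$
Integrate in time and let $j\to\infty$, using (24). The curve $z^\kappa(t)=\Phi_\kappa(-t)u(t)$ then satisfies
$$P_\Lambda(z^\kappa(t)-u_0)=\int_0^tP_\Lambda(X-X_\kappa)(z^\kappa(\tau))\,d\tau .$$
This curve lies in the equicontinuous set $\{u_0\}^*$. By Lemma 5(a), $z^\kappa(t)\to u_0$ in $L^2$ as $\kappa\to\infty$. By (22), the same limit equals $S(-t)u(t)$. Hence $u(t)=S(t)u_0$. The last assertion of part 3 follows from (16). ∎

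## 7. Stability in $L^2$

The next lemma makes energy methods available for data of infinite energy.

**Lemma 6.** *Let $W\in E^1$, let $u_{0,j}\to W$ in $E^0$, and let $t_j\in\mathbb R$. There are $U_j\in E^1$ such that*
$$\|U_j-S(t_j)u_{0,j}\|_2\to0,\qquad M(U_j)\to M(W),\qquad H(U_j)\to H(W).$$

*Proof.* Put $u_j=S(t_j)u_{0,j}$. For each large fixed $\kappa$, we have $H_\kappa(u_j)=H_\kappa(u_{0,j})\to H_\kappa(W)$. By (20), $H_\kappa(W)\to H(W)$. So we can choose $\kappa_j\to\infty$ slowly enough that $H_{\kappa_j}(u_j)\to H(W)$.

By (18), the sequence $[u_j]_{\kappa_j}$ is bounded. Take $U_j=I_{\kappa_j}u_j$, and apply (17) and Lemma 3. ∎

**Proof of Theorem B.** Suppose that the conclusion fails. By continuity in time, for every sufficiently small $\varepsilon>0$ there are $u_{0,j}\to W$ and times $t_j$ such that $S(t_j)u_{0,j}$ has $L^2$ distance exactly $\varepsilon$ from the translates of $W$. Take $U_j$ from Lemma 6. Its distance from these translates tends to $\varepsilon$.

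*The lump.* We use two published results.

- Suppose that $M(U_j)\to m>0$ and $H(U_j)\to\inf\{H(h):h\in E^1(\mathbb R^2),\ M(h)=m\}$. Then a subsequence converges in $E^1$, after translations, to a minimizer, which is a ground state. This is due to de Bouard and Saut [dBS]; see [BGS, Proposition 2.1] for this form.
- Every ground state is a translate of a lump. This is due to Liu, Wei and Yang [LWY].

The mass of $W_c$ is proportional to $\sqrt c$, so it determines $c$. Hence the minimizers at mass $M(W_c)$ are exactly the translates of $W_c$. A subsequence of $U_j$ therefore converges to $W_c$ after translations, which is a contradiction.

*The line soliton.* Since $-Q_c''+cQ_c=3Q_c^2$,
$$(H+\tfrac c2M)(Q_c+h)-(H+\tfrac c2M)(Q_c)=\mathcal L(h)-\int h^3,$$
where
$$\mathcal L(h)=\tfrac12\|ph\|_2^2+\tfrac12\int(c-6Q_c)h^2 .$$
Rousset and Tzvetkov [RT, Lemmas 2.1 and 2.3] proved that, for $c\ell_2<8\pi$, one has $\mathcal L(h)\gtrsim\|h\|_{E^1}^2$ whenever $h\in E^1$ is $L^2$-orthogonal to $Q_c$ and $Q_c'$. Their normalization corresponds to $\ell_2=2\sqrt3\pi$, and scaling preserves $c\ell_2$. Consequently there is $c_0>0$ such that
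$$\mathcal L(h)\ge c_0\|h\|_{E^1}^2-C\Big(\int hQ_c\Big)^2\qquad\text{whenever }\int hQ_c'=0 .$$

For small $\varepsilon$ and large $j$, the distance from $U_j$ to the translates of $Q_c$ is attained. After a translation, $U_j=Q_c+h_j$ with $\int h_jQ_c'=0$ and $\|h_j\|_2\to\varepsilon$. Convergence of the mass gives $\int h_jQ_c\to-\varepsilon^2/2$. By (16), $|\int h_j^3|\lesssim\|h_j\|_2\|h_j\|_{E^1}^2$. Convergence of the mass and energy now yields
$$o(1)\ge(c_0-C\varepsilon)\|h_j\|_{E^1}^2-C\varepsilon^4 .$$
For small $\varepsilon$ this forces $c_0\varepsilon^2/2\le C\varepsilon^4$, which is a contradiction. ∎
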